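\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{alg}{Algorithm}
\newtheorem{remark}{Remark}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\DD{\mathcal{D}}
\def\e{\epsilon}
\def\w{\omega}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Prob}{Prob}

\title{Polynomial Diameter Bounds for Smoothed Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The polynomial Hirsch conjecture asserts that any two vertices of a polyhedron with $n$ facets are joined by a path of length polynomial in $n$. When the inequalities are perturbed by Gaussian noise, smoothed analysis supplies short paths between typical vertices. A polynomial bound for all pairs of vertices has remained open. We prove that, in every dimension and for arbitrary normalized data, noise of standard deviation $\sigma\le1$ makes the expected diameter at most $(n/\sigma)^{C}$, where $C$ is an absolute constant. In particular, Gaussian polyhedra have polynomial expected diameter for every number of constraints. The proof follows the pattern of uniform recovery guarantees in compressed sensing: a deterministic sufficient condition is verified for all supports at once, by a failure probability that outweighs their number.
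\end{abstract}

\section{Introduction}\label{sec:intro}

The simplex method moves along the edges of a polyhedron
\[
P(A,b)=\{x\in\RR^d: Ax\le b\},\qquad A\in\RR^{n\times d}.
\]
The \emph{diameter}, $\diam P$, is the largest distance between two vertices in the graph of bounded edges, and is taken to be zero if there are no vertices. It is a lower bound on the worst-case number of steps of every pivot rule. Santos \cite{Santos} disproved Hirsch's conjectured bound $n-d$ for polytopes. Known general upper bounds are exponential in $d$ \cite{Larman} or quasi-polynomial, of the form $n^{O(\log d)}$ \cite{KK,Todd}. Polynomial bounds are available when every basis is well conditioned \cite{Bonifas,DH16}.

Spielman and Teng \cite{ST} proved that a simplex method takes polynomially many steps in expectation once Gaussian noise is added to $(A,b)$. Their bound has been greatly improved; see \cite{Vershynin,DH,BH}. These results concern objectives chosen independently of the noise. The diameter involves every vertex, including those whose normal cones are exponentially thin, and Dadush and Huiberts \cite{DH} list the lack of a smoothed diameter bound among their open problems.

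Two upper bounds come closest. For perturbed polytopes $P(A,\mathbf 1)$, Narayanan, Shah and Srivastava \cite{NSS} find a set of vertices with polynomial diameter that carries most of a natural geometric measure. The remaining vertices are not controlled. Bonnet, Dadush, Grupel, Huiberts and Livshyts \cite{BDGHL} bound the full diameter for rows uniform on the sphere, provided $n$ is exponentially large in $d$. In the other direction, Bach and Huiberts \cite{BH} give a lower bound on the smoothed diameter, also with exponentially many constraints. To our knowledge no polynomial upper bound was known even for a centered Gaussian matrix with $n=3d$.

Compressed sensing draws the same distinction between a typical signal and every signal. Blanchard, Cartis, Tanner and Thompson \cite{BCTT}, building on \cite{BCT}, obtain guarantees for every sparse signal in two stages. They derive a deterministic condition in which the smallest and largest singular values of submatrices play separate roles. They then verify it for Gaussian matrices by weighing a large deviation exponent against the number of supports. We apply this plan to the sets of tight constraints of a polyhedron and obtain the following.

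\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\ge2$, $d\ge1$ and $0<\sigma\le1$. Let the rows of $(\bar A,\bar b)\in\RR^{n\times(d+1)}$ have Euclidean norm at most one, and obtain $(A,b)$ by adding independent $\mathcal N(0,\sigma^2)$ noise to every entry. Then
\[
\EE\,\diam P(A,b)\le (n/\sigma)^{C}.
\]
\end{thm}

\begin{cor}\label{cor:main}
A bound of the same form holds for $P(A,\mathbf 1)$, where only $A$ is perturbed. In particular, if $G$ is an $n\times d$ standard Gaussian matrix, then $\EE\diam P(G,\mathbf 1)\le n^{C}$ for all $n\ge2$ and all $d$.
\end{cor}

The difficulty is that a bound on the mean length of a path gives only an inverse polynomial failure probability, while there are $\binom nd$ candidate vertices. We therefore allow paths to fail. We show that each failure can be blamed on a facet which can still be reached by a short path, and that this facet was unlikely to be blamed even given everything that happens inside its hyperplane. The walk moves onto that facet and continues there. The probabilities of successive failures then multiply, which supplies the missing exponent.

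Several ingredients have precedents. Releasing constraints one at a time along parametric paths is the scheme of Borgwardt's dimension-by-dimension algorithm \cite{Borgwardt}. Counting pivots through the length of a shadow is due to Kelner and Spielman \cite{KS}; see also \cite{DH}. Repeatedly removing a coordinate on which an event is conditionally unlikely is the idea of the thickness argument of Raz and McKenzie \cite{RM}.

Section \ref{sec:walk} describes the walk and states its guarantee for general data. Section \ref{sec:gauss} gives the estimates for Gaussian data, and Section \ref{sec:discussion} discusses their scope. All proofs are in the Appendix.

We assume $n>d\ge3$, since otherwise the diameter is at most $n$. Write $[n]=\{1,\dots,n\}$ and $N=n/\sigma$. The letter $C$ denotes absolute constants that may change from line to line. The slack of constraint $t$ is $s_t(x)=b_t-A_tx$. A \emph{system} is a tuple $s=(s_0,s_1,\dots,s_n)$ of affine functions, identified with its coefficient matrix, where $s_0$ is an auxiliary objective. For $S\subset[n]$ put
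\[
L_S=\{x: s_t(x)=0\text{ for }t\in S\},\qquad F_S=P(A,b)\cap L_S .
\]
We write $S+j$ for $S\cup\{j\}$, $\partial_uf$ for the derivative of $f$ along $u$, and $\dist$ for graph distance. For a finite union $Z$ of segments, $\TV_Z(f)=\int_Z|df|$.

\section{Parametric Walks and Exceptional Facets}\label{sec:walk}

\subsection{Regular Systems}

Fix an integer $m$ with $\w:=2^{-m}\le(10n)^{-4}$, and let $\DD=\{2^p:p\in\mathbb Z,\ |p|\le8m\}$.

\begin{dfn}\label{def:regular}
A system is \emph{regular} if the following hold.
\begin{enumerate}[(R1)]
\item Every coefficient vector has norm at most $9n^{3/2}$.
\item If $u\ne0$ and $\partial_us_t\ge0$ for all $t\in[n]$, then $\partial_us_0>0$.
\item For every $T\subset[n]$ of size $d$, the submatrix of $A$ with rows in $T$ has smallest singular value at least $\w$, and $|s_t|\ge\w$ at the point $L_T$ for all $t\in[n]\setminus T$. Moreover, for all $j\in[n]$ and $M\in\DD\cup\{0\}$, every coefficient in the expansion $s_0+Ms_j=\text{const}+\sum_{t\in T}y_ts_t$ satisfies $|y_t|\ge\w$.
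\end{enumerate}
\end{dfn}

For a regular system, every nonempty $F_S$ is a simple pointed polyhedron of dimension $d-|S|$. The function $s_0$ has a unique minimizer $v(S)$ on it, and every vertex of $P$ is $v(T)$ for some $T$.

\begin{remark}
As in \cite{BCTT}, the two ends of the spectrum are treated differently. The upper bound (R1) is polynomial. The lower bound in (R3) may be exponentially small, since it enters our estimates only through $|\DD|=16m+1$.
\end{remark}

\subsection{Caps and Shadow Edges}

The definitions in this subsection and the next apply to all systems, regular or not. Fix parameters $0<\e\le1/8$ and $\Lambda_1,\Lambda_3\ge1$, and put
\begin{equation}\label{eq:Lambda}
\Lambda_2=(272+n\Lambda_1)/\e,\qquad \Lambda=5n^2|\DD|\Lambda_3 .
\end{equation}
A \emph{frame} is a triple $(S,j,M)$ with $S\subset[n]$, $|S|\le d-3$, $j\in[n]\setminus S$, $M\in\DD$ and $M\le\w^{-2}$. Its objective is $c=s_0+Ms_j$.

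\begin{dfn}\label{def:cap}
A \emph{cap} of the frame is a compact set $B=\{x\in F_S:c(x)\le\theta\}$ with nonempty interior in $L_S$, together with its level $\theta$. An index $t\in[n]\setminus S$ \emph{touches} $B$ if $s_t$ vanishes at a point of $B$ where $c<\theta$. The cap has \emph{type} $(D,\lambda)\in\DD^2$ if
\[
D/2<\theta-\min_{F_S}c\le D,\qquad \lambda/2<\max\{s_t(x):x\in B,\ t\text{ touches }B\}\le\lambda .
\]
It is then \emph{round} if it contains a point $x_0$ with $c(x_0)<\theta$ and $s_t(x_0)\ge\e\lambda$ for all $t\in[n]\setminus(S+j)$.
\end{dfn}

Let $\|\cdot\|_B$ be the norm with unit ball $B-B$, and put $\osc_Bf=\max_Bf-\min_Bf$. For affine $f$ we have $|\partial_uf|\le\|u\|_B\osc_Bf$, and $\osc_Bs_t\le\lambda$ whenever $t$ touches $B$. For $p\ge1$ define the polytope
\[
U_p(B)=\{x\in L_S:\|x-x'\|_B\le p\text{ for all }x'\in B\}\supset B .
\]

\begin{dfn}\label{def:view}
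A \emph{view} of the frame is a triple $(i,r,H)$ with $i\in[n]\setminus S$, $r\in[n]\setminus(S\cup\{i,j\})$ and $H\in\{L_S,L_{S+j}\}$, such that $\pi=(c,s_i)$ maps $H$ onto $\RR^2$. We allow $i=j$. The polyhedron of the view is
\[
Q=\{x\in H:s_t(x)\ge0\text{ for }t\in[n]\setminus(S\cup\{i,j,r\})\}.
\]
A \emph{shadow edge} is a one-dimensional face of $Q$ which is the full preimage in $Q$ of a one-dimensional face of $\pi(Q)$.

Let $B$ be a cap of type $(D,\lambda)$. Take the shadow edges on which every identically vanishing constraint $s_t$ of $Q$ has $\osc_Bs_t\le p\lambda$, and let $Z_p(B)$ be the part of their union inside $U_p(B)$. An index $l$ touching $B$ is \emph{transversal} if there is a vector $u$ parallel to $H$ with $\partial_u\pi=0$, $\|u\|_B\le1$ and $|\partial_us_l|\ge\e\lambda$.
\end{dfn}

Apart from finitely many points, $\pi$ is injective on the union of the shadow edges.

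\subsection{Exceptional Facets}

\begin{dfn}\label{def:exc}
An index $l\in[n]\setminus S$ is \emph{exceptional} for the frame $(S,j,M)$ if one of the following holds.
\begin{enumerate}[(X1)]
\item Some cap $B$ of some type $(D,\lambda)$ is touched by $l$, has $\max_Bs_l>\lambda/2$, and is not round.
\item $l\ne j$, and $s_0$ has a unique minimizer $v$ on $F_{S+j}$. The indices in $[n]\setminus S$ whose slacks vanish at $v$ form a set $I\ni l$, these slacks are affine coordinates on $L_S$, and the expansion $s_0=s_0(v)+\sum_{t\in I}y^0_ts_t$ on $L_S$ has $|y^0_l|<\e|y^0_j|$.
\item For some view and some round cap $B$ of type $(D,\lambda)$, the index $l$ is transversal and $\TV_{Z_{17}(B)}(s_l)>\Lambda_1\lambda$.
\item For some view with $r\ne l$ and some round cap $B$ of type $(D,\lambda)$ touched by both $l$ and $r$, the set $Z_{17}(B)$ has $\|\cdot\|_B$-length at most $\Lambda_2$, and more than $\Lambda_3$ points of $Z_1(B)$ satisfy $s_r=0$ and $s_l\ge\e^2\lambda/4$.
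\end{enumerate}
\end{dfn}

The four conditions describe, in order, a thin cap, a small multiplier, a long shadow, and too many pivots on a short shadow. They are semialgebraic and hence measurable.

\begin{remark}\label{rem:invariance}
Whether $l$ is exceptional for $(S,j,M)$ depends only on the flat $L_S$ and on the restrictions of $s_0,\dots,s_n$ to it.
\end{remark}

\subsection{The Release Algorithm}

Now let the system be regular and $F_S\ne\emptyset$. The \emph{base vertex} $v$ of a frame is the minimizer of $c$ on $F_S$. An index $l\notin S$ is \emph{reachable} if $F_{S+l}\neq\emptyset$ and the minimizer of $c$ on $F_{S+l}$ is within distance $\Lambda$ of $v$. The frame is \emph{tuned} if either $s_j(v)>0$, or $s_j(v)=0$ and
\begin{equation}\label{eq:tuned}
0<-y_j^0<M\le-2y_j^0,
\end{equation}
where $y^0$ is the expansion of $s_0$ at $v$, as in (X2). If $v=v(S+j)\ne v(S)$, then $\w\le-y_j^0\le\w^{-2}/2$, and the other coefficients are positive. So the power of two satisfying \eqref{eq:tuned} gives a tuned frame with base vertex $v$.

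The algorithm tries to release the constraints of a set $S_0$ one by one. It keeps tight every exceptional facet that it visits.

\begin{alg}[Release]\label{alg:release}\ \\
\textbf{Input:} $S_0=\{j_1<\dots<j_q\}$ with $F_{S_0}\ne\emptyset$.\\
\textbf{Output:} A set $K\subset[n]$ and a walk from $v(S_0)$ to $v(K)$.\\
\textbf{Initialization:} Set $K=\emptyset$ and $v=v(S_0)$.\\
\textbf{Iteration:} For $p=q,q-1,\dots,1$, write $j=j_p$ and $S=K\cup\{j_1,\dots,j_{p-1}\}$, always with the current $K$. While $v\ne v(S)$, do the following.
\begin{enumerate}
\item If $|S|\ge d-2$, move to $v(S)$ and skip steps 2 and 3.
\item If $s_j(v)=0$, choose $M$ by \eqref{eq:tuned}. Otherwise retain the previous $M$.
\item If a reachable index $l$ is exceptional for $(S,j,M)$, take the least such $l$, move to the minimizer of $c$ on $F_{S+l}$, and add $l$ to $K$. Otherwise move to $v(S)$.
\end{enumerate}
\end{alg}

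\begin{thm}\label{thm:det}
For a regular system, Algorithm \ref{alg:release} is well defined, and its output satisfies
\[
\dist(v(S_0),v(K))\le(q+|K|)\Lambda .
\]
\end{thm}

Thus, if $|K|<q/2$ for every nonempty input, repeated use of the algorithm joins every vertex to $v(\emptyset)$ in at most $3d\Lambda$ steps. This is our deterministic sufficient condition.

\section{Diameter Bounds for Polyhedra with Gaussian Data}\label{sec:gauss}

Let $(A,b)$ be as in Theorem \ref{thm:main}. We take
\begin{equation}\label{eq:s0}
s_0=\sum_{t=1}^ns_t+\frac{\sigma}{5n^2}\,g,
\end{equation}
where $g$ is an independent affine function with standard Gaussian coefficients.

\begin{thm}[Regularity]\label{thm:regular}
For a suitable $m\le C(n+\log(1/\sigma))$, the system fails to be regular with probability at most $3/\binom nd$.
\end{thm}

We fix this $m$, so that $|\DD|\le N^C$. For $l\in[n]$ and $h\in\RR^{[n]\setminus\{l\}}$, the \emph{shear} $\Psi_{l,h}$ replaces $s_t$ by $s_t+h_ts_l$ for $t\in[n]\setminus\{l\}$, and fixes $s_0$ and $s_l$. It preserves Lebesgue measure on systems, and it changes nothing on the hyperplane $s_l=0$. The central estimate is that this small amount of randomness already makes $l$ unlikely to be exceptional.

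\begin{thm}[One shear]\label{thm:shear}
Let $\nu,\tau\in(0,1)$. The parameters $\e,\Lambda_1,\Lambda_3$ can be chosen in terms of $n,|\DD|,\nu,\tau$, with $\Lambda\le(n|\DD|/\nu\tau)^C$, so that for every system $s$, every frame $(S,j,M)$ and every $l\in[n]\setminus S$,
\[
\Prob_{h\sim\mathcal N(0,\nu^2I)}\big(l\text{ is exceptional for }(S,j,M)\text{ in }\Psi_{l,h}s\big)\le\tau .
\]
\end{thm}

Together with Remark \ref{rem:invariance}, this gives an exponent proportional to the size of the support.

\begin{thm}[All supports]\label{thm:halving}
There is $\nu=N^{-C}$ such that the following holds for every $\tau\in(0,1)$ and $1\le q\le d$, with the parameters of Theorem \ref{thm:shear}. The probability that the system is regular and that some input of size $q$ gives $|K|\ge q/2$ is at most
\[
\big(4n^4|\DD|\tau\big)^{\lceil q/2\rceil}.
\]
\end{thm}

These three theorems already give a polynomial diameter with high probability. For the expectation, the tail in Theorem \ref{thm:halving} is too weak when $q$ is below an absolute constant. There are only polynomially many such supports, so a first moment bound of the usual kind \cite{ST,DH} suffices for them. We prove the version that we need.

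\begin{thm}[One support]\label{thm:mean}
Fix $S\subset[n]$ and $j\in[n]\setminus S$. Let $X_{S,j}=\dist(v(S+j),v(S))$ if the system is regular and $F_{S+j}\ne\emptyset$, and let $X_{S,j}=0$ otherwise. Then $\EE X_{S,j}\le N^C$.
\end{thm}

\section{Discussion and Conclusions}\label{sec:discussion}

\paragraph{Summary}
Theorem \ref{thm:main} establishes the polynomial Hirsch bound in the smoothed model of \cite{ST}, and Corollary \ref{cor:main} does so for unit right-hand sides. There is no assumption of boundedness, and none on the ratio $n/d$.

\paragraph{Comparison with Earlier Bounds}
Unlike \cite{NSS}, the bound covers every vertex. Unlike \cite{BDGHL}, it covers polynomially many constraints and arbitrary centers. Unlike \cite{Bonifas,DH16}, it allows exponentially ill-conditioned bases. The estimates of \cite{BDGHL} remain much sharper in their own range, as do those of \cite{DH,BH} for a single objective.

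\paragraph{Limitations and Further Questions}
The exponent $C$ is large, and we have not tried to optimize it. The walk need not be monotone in any one objective, so it does not bound the monotone diameter. The dependence on $1/\sigma$ is polynomial, whereas preserving the combinatorial type of a given polyhedron may require exponentially small noise. The worst-case conjecture therefore does not follow.

\appendix
\section{Proofs of Main Results}

\subsection{Technical Lemmas}

We begin with two classical facts of integral geometry.

\begin{lemma}\label{lem:ig}
\begin{enumerate}[(i)]
\item If $Z$ is a finite union of segments and $\phi$ is Lipschitz on each of them, then $\int_\RR\#\{x\in Z:\phi(x)=\eta\}\,d\eta\le\TV_Z(\phi)$.
\item Let $Y\subset\RR^2\times\RR$ be a polytope of Euclidean diameter at most $\Delta$, and let $\xi\sim\mathcal N(0,\varsigma^2I_2)$ with $\varsigma\le1$. Let $\partial_\xi Y$ be the set of points of $Y$ which the map $(p,t)\mapsto p-t\xi$ sends to the boundary of the image of $Y$. The expected length of $\partial_\xi Y$ is at most $C\Delta/\varsigma^2$.
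\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the one-dimensional area formula. In (ii), the direction of $(\xi,1)$ has density at most $C/\varsigma^2$ on the sphere. Suppose $\dim Y=3$. Almost surely $\partial_\xi Y$ consists of the edges $e$ whose two facet normals have inner products of opposite signs with $(\xi,1)$. The set of such directions has area $4\theta_e$, where $\theta_e$ is the angle between the normals. The claim follows because $\sum_e|e|\theta_e$ equals $4\pi$ times the mean width of $Y$ \cite{Schneider}. If $\dim Y\le2$, then almost surely $\partial_\xi Y$ is the boundary of a polygon, a segment or a point, and has length at most $\pi\Delta$.
\end{proof}

In the next lemma, views are defined for $M=0$ exactly as for $M\in\DD$.

\begin{lemma}[Parametric paths]\label{lem:path}
Let the system be regular, and let $(S,j,M)$ be a frame, possibly with $M=0$. Suppose $F_S\neq\emptyset$ and $i\in[n]\setminus S$. Let $\mu$ run over $[0,\infty)$, or over $[-M,\infty)$ if $i=j$.
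\begin{enumerate}[(i)]
\item The minimizers of $c+\mu s_i$ on $F_S$ form a path of bounded edges, along which $s_i$ decreases strictly. The function $c$ increases strictly as one moves away from the vertex for $\mu=0$. If $F_{S+i}\ne\emptyset$, the path ends at the minimizer of $c$ on $F_{S+i}$.
\item Let $e$ be an edge of this path, and let $s_r$, with $r\in[n]\setminus(S\cup\{i,j\})$, not vanish identically on $e$. Put $H=L_{S+j}$ if $e\subset L_{S+j}$, and $H=L_S$ otherwise. Then $(i,r,H)$ is a view, and $e$ lies in one of its shadow edges.
\end{enumerate}
\end{lemma}

\begin{proof}
By (R2), all sublevel sets are compact. By (R3), the linear part of $c$ is not a combination of $d-1$ rows of $A$. Hence $c+\mu s_i$ is constant on no two-dimensional face, and $c$ is constant on no edge. On a minimizing edge we have $dc=-\mu\,ds_i\neq0$. The rest of (i) is the standard description of a parametric linear program.

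For (ii), $s_i$ is not constant on $e$, so $H$ is cut out by at most $d-2$ rows other than $i$. The same independence shows that $\pi$ is onto. Near the relative interior of $e$, the sets $Q$ and $F_S\cap H$ coincide. For the value of $\mu$ belonging to $e$, the set of minimizers of $c+\mu s_i$ on $Q$ is therefore the intersection of $Q$ with the line through $e$. Since $\pi$ is injective on this line, that set is a shadow edge.
\end{proof}

\begin{lemma}[Stability of round caps]\label{lem:stable}
Fix a frame. Let $s'=\Psi_{l,h}s$, where $h$ vanishes on $S+j$ and $|h|_\infty\le\e/16$. Let $B$ and $B'$ be round caps for $s$ and $s'$, of the same type $(D,\lambda)$, both touched by $l$. Then for $p\ge1$,
\[
U_p(B')\subset U_{17p}(B),\qquad\text{and}\qquad \osc_{B'}s_t'\le p\lambda\ \Longrightarrow\ \osc_Bs_t\le17p\lambda .
\]
\end{lemma}

\begin{proof}
The two systems have the same $L_S$, $c$, $s_j$ and $s_l$. Call their faces $F$ and $F'$, and let $v$ minimize $c$ on $F$. For $x\in B$ put $\tilde x=(14v+x+x_0)/16\in B$, with $x_0$ as in Definition \ref{def:cap}. Then $0\le s_l(\tilde x)\le\lambda$, and $s_t(\tilde x)\ge\e\lambda/16$ for $t\in[n]\setminus(S+j)$. Hence $\tilde x\in F'$. Also $c(\tilde x)\le\min_Fc+D/8$.

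Exchanging the two systems gives $\min_Fc\le\min_{F'}c+D/8$. So $c(\tilde x)\le\min_{F'}c+D/4$, and $\tilde x\in B'$. Thus $B\cap B'$ contains a translate of $B/16$, and by symmetry a translate of $B'/16$. It follows that $\|\cdot\|_B\le16\|\cdot\|_{B'}$ and $\osc_B\le16\osc_{B'}$. The first claim now follows from the triangle inequality through a point of $B\cap B'$, and the second from $\osc_B(h_ts_l)\le\lambda$.
\end{proof}

Given a view and a cap $B$, equip $\RR^2$ with the quotient of $\|\cdot\|_B$ under the linear part of $\pi|_H$, and choose an Auerbach basis. After the corresponding linear change of coordinates in $\RR^2$, which does not affect shadow edges, there are vectors $w_1',w_2'$ parallel to $H$ such that
\begin{equation}\label{eq:auerbach}
\|w_a'\|_B=1,\qquad\partial_{w_a'}\pi=e_a,\qquad|\partial_w\pi|_\infty\le\|w\|_B\quad\text{for all $w$ parallel to $H$}.
\end{equation}

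\begin{lemma}[Length of a shadow]\label{lem:length}
Fix a view and a round cap $B$ of type $(D,\lambda)$. If $\TV_{Z_{17}(B)}(s_l)\le\Lambda_1\lambda$ for every transversal $l$, then $Z_{17}(B)$ has $\|\cdot\|_B$-length at most $\Lambda_2$.
\end{lemma}

\begin{proof}
Let $u$ be parallel to $H$ with $\partial_u\pi=0$ and $\|u\|_B=1$. The function $c$ is constant on the line $x_0+tu$, which leaves $B$ in both directions at some $|t|\le1$. It leaves through two different constraints, so one of them is some $l\ne j$. This $l$ touches $B$, and $|\partial_us_l|\ge s_l(x_0)\ge\e\lambda$. So $l$ is transversal.

Now let $w$ be any vector parallel to $H$, and let $p=\partial_w\pi$ in the coordinates \eqref{eq:auerbach}. Applying the above to the direction $w-p_1w_1'-p_2w_2'$ gives
\[
\|w\|_B\le\frac{2|p|_1}{\e}+\frac1{\e\lambda}\sum_{l\text{ transversal}}|\partial_ws_l| .
\]
The set $\pi(Z_{17}(B))$ lies on the boundary of a convex set and inside a square of side $34$, so its $\ell_1$-length is at most $136$. Integrating the displayed inequality along $Z_{17}(B)$ gives the bound $(272+n\Lambda_1)/\e$.
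\end{proof}

\subsection{Proofs for the Release Algorithm}

\begin{lemma}\label{lem:dichotomy}
Consider a regular system and a tuned frame with base vertex $v$. If no reachable index is exceptional, then $\dist(v,v(S))\le\Lambda$.
\end{lemma}

\begin{proof}
Let $I$ be the set of indices outside $S$ that are tight at $v$. They are all reachable. On $L_S$ we have $c=c(v)+\sum_{t\in I}y_ts_t$, with $y_t\ge\w$.

\emph{Claim.} Consider a portion of a path of Lemma \ref{lem:path}, for some index $i$, running from $v$ to a vertex $x^*\ne v$. If every index touching the cap of level $c(x^*)$ is reachable, then this portion has at most $\Lambda$ edges.

Put $\delta^*=c(x^*)-c(v)$. Assign to each interior vertex $x$ of the portion the cap $B$ of level $c(v)+\delta$, where $\delta=2^{-p}\delta^*$, $p\ge0$ is an integer, and
\[
\delta/2\le c(x)-c(v)<\delta .
\]
By (R1) and (R3), vertices have norm at most $9n^2/\w$, and $\w^2\le\delta\le\w^{-4}$. So at most $|\DD|$ caps are used. On $B$ the slacks in $I$ are at most $\w^{-5}$, and hence all slacks are at most $\w^{-7}$. Some slack in $I$ is at least $\w$ at $x$. Therefore $B$ has a type $(D,\lambda)\in\DD^2$.

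Every index touching $B$ is reachable, and so is not exceptional. Condition (X1) fails for the touching index with the largest slack on $B$, so $B$ is round. Condition (X3) fails for all touching indices, so by Lemma \ref{lem:length} the set $Z_{17}(B)$ has length at most $\Lambda_2$ in every view.

Evaluating $c$ at the point $x_0$ of Definition \ref{def:cap} gives $\sum_{t\in I\setminus\{j\}}y_t\le\delta/(\e\lambda)$. If $j\in I$, choose any $t\in I\setminus\{j\}$. By \eqref{eq:tuned} and the failure of (X2) for $t$,
\[
y_j=M+y_j^0\le|y_j^0|\le y^0_t/\e=y_t/\e .
\]
In all cases $\sum_{t\in I}y_t\le2\delta/(\e^2\lambda)$. Since $\sum_{t\in I}y_ts_t(x)\ge\delta/2$, there is $l\in I$ with
\begin{equation}\label{eq:bigslack}
s_l(x)\ge\e^2\lambda/4 .
\end{equation}

Now let $e$ be an edge of the portion other than the first and the last. At each endpoint of $e$, one constraint becomes tight that is not tight on all of $e$. These two constraints are different, and neither is $i$, because $s_i>0$ at interior vertices. Choose an endpoint $x$ whose constraint $r$ is not $j$. Let $B$ and $l$ belong to $x$ as above, and let $(i,r,H)$ be the view from Lemma \ref{lem:path}(ii). Every constraint outside $S$ that is tight at $x$ touches $B$. Hence $r$ touches $B$ and $x\in Z_1(B)$. Also $l$ touches $B$, and $l\ne r$ by \eqref{eq:bigslack}.

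Since (X4) fails for $l$, each choice of $(B,r,H,l)$ accounts for at most $\Lambda_3$ vertices $x$. Each vertex is chosen by at most two edges. The number of edges is thus at most $2+4n^2|\DD|\Lambda_3\le\Lambda$, which proves the claim.

Order the indices $i\notin S$ with $F_{S+i}\ne\emptyset$ by the value $\min_{F_{S+i}}c$. Those in $I$ come first. For any other $i$, the indices touching the cap of level $\min_{F_{S+i}}c$ have strictly smaller values. By the claim and induction, all of these indices are reachable. Finally, if $v\neq v(S)$, apply the claim with $i=j$ and $\mu$ running from $0$ to $-M$. This portion ends at $v(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Whenever the body of the while loop is entered, $j\notin S$ and one of the following holds: either $v=v(S+j)$, or $s_j(v)>0$ and $v$ minimizes $s_0+Ms_j$ on $F_S$. The first holds when a new value of $p$ begins. Adding an index $l\ne j$ preserves the alternative. Adding $l=j$ ends the while loop, because $c=s_0$ on $F_{S+j}$.

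So step 2 always produces a tuned frame with base vertex $v$. Each move either enlarges $K$ or ends a while loop, and there are at most $q+|K|$ moves. The last loop ends at $v(K)$. A move in step 1 takes at most $n$ edges, since the face has dimension at most two. A move in step 3 takes at most $\Lambda$ edges, by reachability or by Lemma \ref{lem:dichotomy}.
\end{proof}

\subsection{Proofs for a Single Shear}

\begin{proof}[Proof of Theorem \ref{thm:shear}]
Set
\[
\tau'=\frac{\tau}{8n^2|\DD|^2},\qquad\e=\frac{\tau'\nu}{8n},\qquad\nu'=\frac{\e\tau'}{100n},\qquad\varsigma=\frac{\nu'\e}{1000n},
\]
\[
\Lambda_1=\frac{C_0}{\varsigma^2\tau'},\qquad\Lambda_3=\frac{256\Lambda_2}{\e^3\tau'},
\]
where $C_0$ is a large absolute constant. Then $\Lambda$ in \eqref{eq:Lambda} has the stated size. There are at most $2n^2|\DD|^2$ choices of view and type. It therefore suffices to bound the probability of each of (X1)--(X4) by $\tau'$ for one fixed choice. Shears by the same $l$ compose by adding their vectors, so we may condition on one independent part of $h$ and vary the rest.

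\emph{Condition (X1).} Let $T=[n]\setminus(S\cup\{j,l\})$, which is nonempty. Write $h=h^\perp+\eta\mathbf 1_T$, where $\eta\sim\mathcal N(0,\nu^2/|T|)$ is independent of $h^\perp$, and fix $h^\perp$. Then $L_S$, $c$, $s_l$ and $F_{S+l}$ do not depend on $\eta$.

Suppose (X1) holds at $\eta$ and at $\eta'\ge\eta+8\e$, with faces $F\subset F'$, caps $B,B'$ and levels $\theta,\theta'$. Since $l$ touches both caps,
\[
\theta\le\min_{F_{S+l}}c+D<\theta'+D\le\min_{F'}c+2D .
\]
Take $x\in B$ with $s_l(x)>\lambda/2$. In the system for $\eta'$, every slack outside $S+j$ is at least $4\e\lambda$ at $x$. Let $v'$ minimize $c$ on $F'$, and put $x_0=(3v'+x)/4$. Then $c(x_0)<\min_{F'}c+D/2<\theta'$, and the same slacks are at least $\e\lambda$ at $x_0$. So $B'$ is round, a contradiction. The values of $\eta$ satisfying (X1) thus lie in an interval of length $8\e$, which has probability at most $8\e\sqrt n/\nu\le\tau'$.

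\emph{Condition (X2).} Fix all coordinates of $h$ except $\eta=h_j$. When (X2) holds, $v$ is the unique minimizer of $s_0$ on $F_{S+j+l}$, which does not depend on $\eta$. So any two values $\eta,\eta'$ satisfying (X2) have the same $v$ and the same $I$. Passing from $\eta$ to $\eta'$ leaves $y_j^0$ unchanged and subtracts $(\eta'-\eta)y_j^0$ from $y_l^0$. Hence $|\eta'-\eta|<2\e$, and the probability is at most $\e/\nu\le\tau'$.

\emph{Condition (X3).} Let $J=[n]\setminus(S\cup\{i,j,r,l\})$. Write $h=h'+h''$ with independent Gaussian summands, where $h''\sim\mathcal N(0,\nu'^2I_J)$ is supported on $J$. Fix $h'$, which fixes $H$ and $\pi$. Denote by $s_t[z]$ the slacks after the shear by $h'+z$. Call $h''$ \emph{small} if $|h''|_\infty\le\e/32$. By Markov's inequality, this fails with probability at most $\tau'/3$.

We may suppose that (X3) holds for some small value $z_0$. Fix $z_0$, its cap $B$, and a vector $u$ showing that $l$ is transversal. These choices do not depend on $h''$. Let $R$ be the set of constraints $t$ of $Q$ with $\osc_Bs_t[z_0]\le289\lambda$, and put
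\[
Q_R[z]=\{x\in H:s_t[z](x)\ge0\text{ for }t\in R\}.
\]
Suppose that $h''$ is small and satisfies (X3) with a cap $B'$, and write $Z=Z_{17}(B')$. By Lemma \ref{lem:stable}, $Z\subset U_{289}(B)$, and all constraints of $Q$ vanishing identically on the shadow edges that make up $Z$ belong to $R$. Deleting the other constraints does not affect the optimality of these edges. Consequently
\begin{equation}\label{eq:boundary}
Z\subset Q_R[h''],\qquad\pi(Z)\text{ lies on the boundary of }\pi(Q_R[h'']).
\end{equation}

We now trade part of the noise in the constraints for a change in the direction of projection. Use the coordinates \eqref{eq:auerbach} for $B$, and put
\[
w_a=w_a'-\frac{\partial_{w_a'}s_l}{\partial_us_l}\,u,\qquad w(\xi)=\xi_1w_1+\xi_2w_2\quad(\xi\in\RR^2).
\]
Then $\partial_{w(\xi)}s_l=0$, $\partial_{w(\xi)}\pi=\xi$ and $\|w(\xi)\|_B\le3|\xi|/\e$. Define $\Gamma:\RR^2\to\RR^J$ by
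\[
(\Gamma\xi)_t=\partial_{w(\xi)}s_t[z]/\lambda\quad\text{for }t\in R\setminus\{l\},
\]
and by zero in the other coordinates. This does not depend on $z$, and $\|\Gamma\|\le867\sqrt n/\e\le\nu'/\varsigma$. We may therefore write $h''=z+\Gamma\xi$, where $\xi\sim\mathcal N(0,\varsigma^2I_2)$ is independent of the Gaussian vector $z$. Fix $z$.

The map $\Phi(x)=x+(s_l(x)/\lambda)w(\xi)$ preserves $H$ and $s_l$, and
\[
s_t[h''](x)=s_t[z](\Phi x)\quad(t\in R),\qquad\pi(x)=\pi(\Phi x)-\frac{s_l(\Phi x)}{\lambda}\,\xi .
\]
Since $l$ touches $B$, we have $|s_l|\le289\lambda$ on $U_{289}(B)$. So $\Phi(Z)\subset U_{578}(B)$ provided $|\xi|\le\e/3$, which fails with probability at most $\tau'/3$.

Let $Y$ be the image of $Q_R[z]\cap U_{578}(B)$ under $(\pi,s_l/\lambda)$. This polytope does not depend on $\xi$, and its diameter is at most $C$. Its image under $(p,t)\mapsto p-t\xi$ is contained in $\pi(Q_R[h''])$. By \eqref{eq:boundary}, the map $(\pi,s_l/\lambda)\circ\Phi$ sends $Z$ into $\partial_\xi Y$, injectively apart from finitely many points. Hence $\partial_\xi Y$ has length at least $\TV_Z(s_l)/\lambda>\Lambda_1$. By Lemma \ref{lem:ig}(ii), this has probability at most $C/(\varsigma^2\Lambda_1)\le\tau'/3$. The three error terms sum to at most $\tau'$.

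\emph{Condition (X4).} Fix all coordinates of $h$ except $\eta=h_r$. Then $H$, $\pi$ and the constraints of $Q$ are fixed. Partition $\RR$ into intervals of length $\e/16$. Consider one that contains a value $\eta_0$ satisfying (X4), with cap $B$. Let $\phi=s_r/s_l$, computed at $\eta_0$, and put
\[
Z^*=Z_{17}(B)\cap\{s_l\ge\e^2\lambda/4,\ |\phi|\le1\}.
\]
Both $l$ and $r$ touch $B$, so on $Z^*$ we have
\[
|d\phi|\le(|ds_r|+|ds_l|)/s_l\le8\e^{-2}\|dx\|_B .
\]
Thus $\TV_{Z^*}(\phi)\le8\Lambda_2/\e^2$.

If $\eta$ in the same interval satisfies (X4) with a cap $B'$, then $Z_1(B')\subset Z_{17}(B)$ by Lemma \ref{lem:stable}. So $\phi$ takes the value $\eta_0-\eta$ at more than $\Lambda_3$ points of $Z^*$. By Lemma \ref{lem:ig}(i), such $\eta$ occupy a fraction at most $128\Lambda_2/(\e^3\Lambda_3)=\tau'/2$ of the interval. The upper Riemann sum of the $\mathcal N(0,\nu^2)$ density over our partition is at most $2$, because $\e\le\nu$. The probability of (X4) is therefore at most $\tau'$.
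\end{proof}

\subsection{Proofs for Gaussian Data}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Except with probability $(n+1)e^{-9n/2}\le2^{-n}$, all $n+1$ standard Gaussian noise vectors have norm at most $4\sqrt n$. The coefficient vectors of $s_1,\dots,s_n$ then have norm at most $5\sqrt n$, and (R1) holds.

The smallest singular value of a matrix with $d$ columns is at least $d^{-1/2}$ times the least distance from a column to the span of the others. For $A$, each such distance is below $\sigma/n$ with probability at most $n^{-(n-d+1)}$. So $|Au|\ge\sigma n^{-3/2}|u|$ for all $u$, except with probability $n^{-(n-d)}\le1/\binom nd$. For $u$ as in (R2), formula \eqref{eq:s0} then gives
\[
\partial_us_0\ge|Au|_1-\tfrac45\sigma n^{-3/2}|u|>0 .
\]

For (R3), fix $T$. The singular value bound fails with probability at most $d^{3/2}\w/\sigma$, by the same distance estimate. Each slack bound fails with probability at most $\w/\sigma$, by the noise in $b_t$. Each coefficient $y_t$ equals $\partial_u(s_0+Ms_j)$ for a vector $u$ determined by $A$, with $\partial_us_t=1$. When the rows have norm at most $5\sqrt n$, we have $|u|\ge1/(5\sqrt n)$, so the noise $g$ makes $|y_t|<\w$ with probability at most $25n^{5/2}\w/\sigma$. The union bound over all choices is at most $2^nn^Cm2^{-m}/\sigma$, which is below $2^{-n}$ for $m$ of the stated order.
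\end{proof}

The system $s$ is a Gaussian vector. Put $\e_0=\sigma/(5n^2)$. Its columns are independent, and the covariance of each has quadratic form
\[
\sigma^2\sum_{t=1}^n(u_t+u_0)^2+\e_0^2u_0^2\ \ge\ \frac{\e_0^2}{2n+1}|u|^2 .
\]
Hence
\begin{equation}\label{eq:cov}
\operatorname{Cov}(s)\succeq\nu_0^2I\qquad\text{for some }\nu_0=N^{-C}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:halving}]
Let $k=\lceil q/2\rceil$. Suppose some input $S_0$ gives $|K|\ge k$. Record $S_0$, and for $a=1,\dots,k$ record the $a$th index $l_a$ added to $K$, together with the values $p_a$ and $M_a$ in force at that time. There are at most
\[
n^q(n^2|\DD|)^k\le(n^4|\DD|)^k
\]
possible records. Fix one, and let $E_a$ be the set of systems in which $l_a$ is exceptional for the frame
\[
\big(\{l_1,\dots,l_{a-1}\}\cup\{j_1,\dots,j_{p_a-1}\},\ j_{p_a},\ M_a\big).
\]
Put $E=E_1\cap\dots\cap E_k$, and let $\mathcal R$ be the set of regular systems. It suffices to show that $\Prob(\mathcal R\cap E)\le(4\tau)^k$.

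Let $h_1,\dots,h_k$ be independent $\mathcal N(0,\nu^2I)$ vectors, and put
\[
\Psi=\Psi_{l_1,h_1}\circ\dots\circ\Psi_{l_k,h_k}.
\]
By Remark \ref{rem:invariance}, $E_a$ is invariant under shears by $l_1,\dots,l_{a-1}$. So for a fixed system $s$, the event $\Psi s\in E_a$ is the same as $\Psi_{l_a,h_a}\cdots\Psi_{l_k,h_k}s\in E_a$. It depends only on $h_a,\dots,h_k$, and by Theorem \ref{thm:shear} its probability given $h_{a+1},\dots,h_k$ is at most $\tau$. Hence
\begin{equation}\label{eq:product}
\Prob_h(\Psi s\in E)\le\tau^k\qquad\text{for every }s.
\end{equation}

Let $f$ be the density of $s$. By \eqref{eq:cov}, $\log f$ is $N^C$-Lipschitz on the convex set of systems whose rows have norm at most $18n^{3/2}$. Choose $\nu=N^{-C}$ so small that a shear with $|h|\le2\sqrt n\,\nu$ multiplies the largest row norm by at most $1+1/(2n)$, and changes $\log f$ by at most one within this set.

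With probability at least $(3/4)^k$, all $|h_a|\le2\sqrt n\,\nu$. For such $h$, undoing the shears one at a time shows that $f(\Psi s)\le e^kf(s)$ whenever $\Psi s\in\mathcal R$. Since $\Psi$ preserves Lebesgue measure,
\[
\Prob(\mathcal R\cap E)=\int f(\Psi s)\mathbf 1_{\mathcal R\cap E}(\Psi s)\,ds\le e^k\int f(s)\mathbf 1_E(\Psi s)\,ds .
\]
Integrating over these $h$ and using \eqref{eq:product} gives $\Prob(\mathcal R\cap E)\le(4e\tau/3)^k\le(4\tau)^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
We may assume $k=d-|S|\ge3$. By \eqref{eq:cov}, $s$ is the sum of a Gaussian system and independent $\mathcal N(0,\nu_0^2)$ noise in every coefficient. Condition on the first summand and on the rows in $S$.

Let $x_S$ be the point of $L_S$ nearest the origin, let $\kappa=(1+|x_S|^2)^{1/2}$, and parametrize $L_S$ by $x=x_S+\kappa Vz$, where $V$ has orthonormal columns. The coefficients of $s_t/\kappa$ in the basis $1,z_1,\dots,z_k$ are the inner products of the original coefficient vector with an orthonormal family. After dividing all functions by $\kappa$, these coefficients therefore still carry independent $\mathcal N(0,\nu_0^2)$ noise. Their unconditional second moments are at most $N^C$.

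Join $v(S+j)$ to $v(S)$ by the path of Lemma \ref{lem:path} with $M=0$ and $i=j$. Each of its edges has an endpoint at which a constraint $r\ne j$ becomes tight. This endpoint is a zero of $s_r$ on the union $Z^r$ of the shadow edges of the view $(j,r,L_S)$, and $Z^r$ does not depend on $s_r$. In a regular system, every vertex satisfies
\begin{equation}\label{eq:region}
|z|_\infty\le2\rho,\qquad|\ell(z)|\ge\rho
\end{equation}
for some $\rho\in\DD$ with $\rho\ge1$ and some $\ell\in\{1,z_1,\dots,z_k\}$. It suffices to bound the expected number of zeros for fixed $r,\rho,\ell$. Let $Z$ be the part of $Z^r$ satisfying \eqref{eq:region}.

Write $s_r=\tilde s_r+\eta\ell$, where $\eta$ is the remaining noise in the coefficient of $\ell$. Let $|\cdot|_1$ denote the $\ell_1$ norm of the coefficients. By Lemma \ref{lem:ig}(i), the mean over $\eta$ of the number of zeros on $Z$ is at most
\[
\nu_0^{-1}\TV_Z(\tilde s_r/\ell)\le\frac{3|\tilde s_r|_1}{\nu_0\rho}\sum_{a=1}^k\TV_Z(z_a).
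\]
For each $a$, write $(s_0,s_j)=\tilde\pi-z_a\xi$, where $-\xi$ is the remaining noise in the two coefficients of $z_a$. Let $Y$ be the image of $Q\cap\{|z|_\infty\le2\rho\}$ under $(\tilde\pi,z_a)$. Then $Z$ maps into $\partial_\xi Y$, injectively apart from finitely many points. By Lemma \ref{lem:ig}(ii), the mean over $\xi$ of $\TV_Z(z_a)$ is at most $C\rho(1+|\tilde\pi|_1)/\nu_0^2$. The factors $\rho$ cancel, and the remaining expectations are at most $N^C$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are at most $\binom nd$ vertices, so by Theorem \ref{thm:regular} the systems that are not regular contribute at most $3$ to the expectation.

For $u\ge1$ take $\tau=1/(4n^4|\DD|u)$ in Theorem \ref{thm:halving}. Then $\Lambda\le(Nu)^{C_1}$ for an absolute integer $C_1$. Put $q_0=4C_1$. For a regular system, let $\Delta$ be the largest distance from a vertex to the set
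\[
\{v(S):|S|\le q_0,\ F_S\ne\emptyset\}.
\]
Put $\Delta=0$ if the system is not regular or $P$ is empty. Note that $\Delta$ does not depend on $u$.

By Theorem \ref{thm:halving}, the probability that the system is regular and some input of size $q>q_0$ gives $|K|\ge q/2$ is at most $nu^{-2C_1}$. For any other regular system, start at a vertex $v(T)$ and apply Algorithm \ref{alg:release} repeatedly, each output being the next input, until the size is at most $q_0$. The sizes at least halve, so by Theorem \ref{thm:det} the total distance is at most $3d\Lambda$. Hence
\[
\Prob\big(\Delta>3n(Nu)^{C_1}\big)\le nu^{-2C_1}\qquad(u\ge1),
\]
and $\EE\Delta\le3n(n+1)N^{C_1}$. Finally, for a regular system,
\[
\diam P\le2\Delta+2\sum_{|S|<q_0}\ \sum_{j\notin S}X_{S,j}.
\]
The sum has at most $n^C$ terms, and Theorem \ref{thm:mean} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
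Let $f$ be the density of $A$, and let $\mathcal G$ be the set of matrices whose rows have norm at most $5\sqrt n$. Its complement has probability at most $2^{-n}$ and contributes at most one to the expectation.

Let $(W,g')$ be an independent standard Gaussian $n\times(d+1)$ matrix. For a small $\gamma>0$, put
\[
\beta=\mathbf 1+\gamma g',\qquad A^\circ=\operatorname{diag}(\beta)A-\gamma W .
\]
With probability at least $1/2$, all entries of $(W,g')$ are at most $n$ in absolute value. Fix such a value, and let $A\in\mathcal G$. For a suitable $\gamma=N^{-C}$, we have $\beta>0$, the map $A\mapsto A^\circ$ has Jacobian at least $1/2$, $f(A)\le2f(A^\circ)$, and the rows of $A^\circ$ have norm at most $6\sqrt n$. Moreover $P(A,\mathbf 1)=P(A^\circ+\gamma W,\beta)$. Changing variables and averaging over $(W,g')$ gives
\[
\int_{\mathcal G}f(A)\diam P(A,\mathbf 1)\,dA\le8\sup_{A^\circ}\ \EE\diam P(A^\circ+\gamma W,\mathbf 1+\gamma g'),
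\]
where the supremum is over matrices with rows of norm at most $6\sqrt n$. After dividing all data by $7\sqrt n$, Theorem \ref{thm:main} bounds the right side by $N^C$. The last statement of the corollary is the case $\bar A=0$, $\sigma=1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH} E. Bach and S. Huiberts. Optimal smoothed analysis of the simplex method. arXiv:2504.04197, 2025.
\bibitem{BCT} J. D. Blanchard, C. Cartis and J. Tanner. Compressed sensing: how sharp is the restricted isometry property? \emph{SIAM Review} 53, 2011.
\bibitem{BCTT} J. D. Blanchard, C. Cartis, J. Tanner and A. Thompson. Phase transitions for greedy sparse approximation algorithms. arXiv:1004.1821, 2010.
\bibitem{Bonifas} N. Bonifas, M. Di Summa, F. Eisenbrand, N. H\"ahnle and M. Niemeier. On sub-determinants and the diameter of polyhedra. \emph{Discrete Comput. Geom.} 52, 2014.
\bibitem{BDGHL} G. Bonnet, D. Dadush, U. Grupel, S. Huiberts and G. Livshyts. Asymptotic bounds on the combinatorial diameter of random polytopes. In \emph{Proc. SoCG}, 2022.
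\bibitem{Borgwardt} K. H. Borgwardt. \emph{The Simplex Method: A Probabilistic Analysis}. Springer, 1987.
\bibitem{DH16} D. Dadush and N. H\"ahnle. On the shadow simplex method for curved polyhedra. \emph{Discrete Comput. Geom.} 56, 2016.
\bibitem{DH} D. Dadush and S. Huiberts. A friendly smoothed analysis of the simplex method. arXiv:1711.05667; in \emph{Proc. STOC}, 2018.
\bibitem{KK} G. Kalai and D. J. Kleitman. A quasi-polynomial bound for the diameter of graphs of polyhedra. \emph{Bull. Amer. Math. Soc.} 26, 1992.
\bibitem{KS} J. A. Kelner and D. A. Spielman. A randomized polynomial-time simplex algorithm for linear programming. In \emph{Proc. STOC}, 2006.
\bibitem{Larman} D. G. Larman. Paths on polytopes. \emph{Proc. London Math. Soc.} 20, 1970.
\bibitem{NSS} H. Narayanan, R. Shah and N. Srivastava. A spectral approach to polytope diameter. In \emph{Proc. ITCS}, 2022.
\bibitem{RM} R. Raz and P. McKenzie. Separation of the monotone NC hierarchy. \emph{Combinatorica} 19, 1999.
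\bibitem{Santos} F. Santos. A counterexample to the Hirsch conjecture. \emph{Ann. of Math.} 176, 2012.
\bibitem{Schneider} R. Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Second edition, Cambridge University Press, 2014.
\bibitem{ST} D. A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time. \emph{J. ACM} 51, 2004.
\bibitem{Todd} M. J. Todd. An improved Kalai--Kleitman bound for the diameter of a polyhedron. \emph{SIAM J. Discrete Math.} 28, 2014.
\bibitem{Vershynin} R. Vershynin. Beyond Hirsch conjecture: walks on random polytopes and smoothed complexity of the simplex method. \emph{SIAM J. Comput.} 39, 2009.
\end{thebibliography}

\end{document}
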